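\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\MM}{\mathcal M}
\newcommand{\BM}{\overline{\mathcal M}}
\newcommand{\BEff}{\overline{\operatorname{Eff}}}
\newcommand{\WP}{\omega_{\mathrm{WP}}}
\newcommand{\bbF}{\mathbb F}

\title{The effective cone of $\BM_g$ in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1\le i=o(g)$, the supremum of $b_i/a$ over effective divisors $a\lambda-\sum b_j\delta_j$ on $\BM_g$ is asymptotic to $i^2\log^2(g/i)/3\pi^2$. A single divisor approaches all these bounds at once, together with the bound for $\delta_0$. In these coordinates the effective cone is therefore asymptotically simplicial.
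\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\BM_g$ be the moduli space of stable complex curves of genus $g$. A divisor class on it has the form $a\lambda-\sum b_i\delta_i$ with $0\le i\le g/2$. To describe the pseudoeffective cone $\BEff(\BM_g)$ is to say how large the ratios $b_i/a$ can be, separately and jointly. The problem goes back to work on the Kodaira dimension and on the slope conjecture, see \cite{HMu,EH,HMo,FP} and the survey \cite{CFM}.

The Brill--Noether divisors have $b_i/a=i(g-i)/(g+3)$ for $i\ge1$, and Moriwaki's class \cite{Mo} has about half of this. Recently Bakker and Grushevsky \cite{BG} proved that the largest $b$ for which $\lambda-b\sum\delta_i$ is pseudoeffective lies between two constant multiples of $\log^2g$. Their theorem describes one plane section of the cone, up to a bounded factor.

It leaves open how far the cone extends in the direction of each separating divisor $\delta_i$, and whether vanishing along one boundary divisor must be traded against vanishing along another. We answer both questions, with sharp constants, for all $i=o(g)$. Put
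$$L_0=\log g,\qquad L_i=4i\log(g/i)\quad (i\ge1),\qquad \beta_i=\frac{L_i^2}{48\pi^2}.$$

\begin{theorem}\label{thm:main}
For every $\varepsilon\in(0,1)$ there is $\eta>0$ such that the following hold for all large $g$.
\begin{enumerate}
\item[(i)] The class
$$\lambda-(1-\varepsilon)\sum_{0\le i\le\eta g}\beta_i\delta_i-\frac1{500}\sum_{\eta g<i\le g/2}i^2\delta_i$$
is big.
\item[(ii)] If $a\lambda-\sum b_i\delta_i$ is pseudoeffective, then $b_i\le(1+\varepsilon)\beta_i\,a$ for $0\le i\le\eta g$.
\end{enumerate}
\end{theorem}

Thus, modulo the $\delta_i$ with $i>\eta g$, the cone lies between the two simplicial cones spanned by the boundary classes and by $\lambda-(1\mp\varepsilon)\sum\beta_i\delta_i$. For example, the best ratio for elliptic tails is $b_1/a\sim\log^2g/3\pi^2$, and the ratios then grow almost quadratically in $i$. Our main concern is with $i\ge1$, but the same proof covers $i=0$, where it gives the slope $(48\pi^2+o(1))/\log^2g$. We do not find the constant when $i$ is comparable to $g$.

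The numbers $L_i$ come from hyperbolic geometry. For $X\in\MM_g$, let $\ell_0(X)$ be the least length of a nonseparating simple closed geodesic. For $i\ge1$, let $\ell_i(X)$ be the least length of a simple closed geodesic that cuts off genus $i$. The thick part of $\MM_g$ needs $g^{2g}e^{O(g)}$ Teichm\"uller balls of fixed radius to cover it \cite{FKM}. We show that far fewer are needed where some $\ell_i$ exceeds $L_i$.

\begin{theorem}\label{thm:rare}
For all $\varepsilon,c\in(0,1)$ there are $\eta,c',\rho>0$ with the following property for large $g$. The surfaces $X\in\MM_g$ that have systole at least $c\log g$, and satisfy $\ell_i(X)>(1+\varepsilon)L_i$ for some $0\le i\le\eta g$, are covered by $g^{(2-c')g}$ Teichm\"uller balls of radius $\rho$.
\end{theorem}

Here is the method. For Theorem~\ref{thm:main}(i) we pull back repeatedly along gluing maps and then forget the marked points. This scheme is due to Bakker and Grushevsky, who build on Tai \cite{T}. We run it for many types of nodes at once, and a covering curve of negative degree keeps the large coefficients from being lost at the end. For (ii) we show that a section vanishing to high order on the boundary attains its maximum norm at a surface whose geodesics are long. Analytic test discs, made by plumbing, already occur in \cite{BG}. Ours are made by grafting and give the exact constant. A class violating (ii) would then have so many sections that their maxima could not all lie in the set of Theorem~\ref{thm:rare}.

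Section~\ref{sec:prelim} collects facts on divisors and volumes. Section~\ref{sec:graft} relates vanishing orders to lengths, and Section~\ref{sec:restrict} proves Theorem~\ref{thm:main}(i). In Section~\ref{sec:graph} we encode surfaces by trivalent graphs. Sections~\ref{sec:small} and~\ref{sec:large} find short geodesics for bounded and for large $i$, and complete the proofs.

\section{Preliminaries on divisors and volumes}\label{sec:prelim}

All classes are taken on the moduli stacks, with real coefficients. On $\BM_{h,n}$ the class $\kappa=\kappa_1$ is ample and the classes $\psi_q$ are nef. We write $\omega=2\pi^2\kappa$. On $\BM_g$ we have $\kappa=12\lambda-\delta$, where $\delta=\sum\delta_i$. An effective divisor on $\BM_g$ with no boundary component has $a\ge0$ and all $b_i\ge0$. Indeed, moving one branch of the node in each boundary divisor gives $b_i\ge0$ for $i\geq1$ and $(2g-2)b_0\ge b_1$.

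On $\BM_{h,n}$, let $\delta_0$ be the class of the irreducible nodal curves. For $j\ge1$, let $\delta_j$ be the class of the curves with an \emph{unmarked} tail of genus $j$. These divisors are the images of the gluing maps
$$\xi_0:\BM_{h-1,n+2}\to\BM_{h,n},\qquad \xi_j:\BM_{h-j,n+1}\times\BM_{j,1}\to\BM_{h,n}.$$
The class $\kappa$ pulls back to the sum of the $\kappa$ classes of the factors. If $\psi',\psi''$ belong to the two branches of the node, then
\begin{equation}\label{eq:glue}
\xi_j^*\delta_j\ge\delta_j-\psi'-\psi'',\qquad \xi_j^*\delta_i\ge\delta_i\quad(i\ne j).
\end{equation}
Here the boundary classes on the right are those of the first factor, and $\ge$ means that the difference is effective. See \cite{AC} for these formulas and for those of the forgetful map.

For a class $D$ on a space of dimension $N$, put $v(D)=\limsup h^0(mD)/m^N$, extended to real classes by continuity. Let $E=\sum t_j\delta_j$ with $t_j\ge0$. For $0\le\tau\le1$ we have
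\begin{equation}\label{eq:filter}
v(D-\tau E)\le v(D-E)+\sum_jt_j\int_\tau^1v\big(\xi_j^*(D-\tau'E)\big)\,d\tau'.
\end{equation}
For reduced $E$ this is \cite[Lemma 2.3 and Remark 2.4]{BG}. The proof allows weights: the derivative of the volume is linear in $E$, and along a prime divisor it is a restricted volume \cite{BFJ}.

By \cite{Mi1}, the Weil--Petersson volumes are
$$V_{h,n}(l_1,\dots,l_n)=\int_{\BM_{h,n}}\exp\Big(\omega+\frac12\sum l_q^2\psi_q\Big).$$
They are polynomials of degree $6h-6+2n$ with nonnegative coefficients. Write $V_{h,n}$ for the value at $0$, put $V_h=V_{h,0}$, and let $W(\chi)=(\chi-1)!\,(4\pi^2)^\chi/\sqrt\chi$. With an absolute constant $C$,
\begin{equation}\label{eq:vol}
V_{h,n}(l)\le e^{\sum l_q/2}\,V_{h,n},\qquad V_{h,n}\le C\,W(2h-2+n),\qquad W(2h-2)\le C\,V_h.
\end{equation}
The first bound is in \cite[Lemma 3.2]{Mi2}. For $n\le3$ the others follow from \cite[Theorem 1.2]{MZ}. The inequality $V_{h-1,n+4}\le V_{h,n+2}$ of \cite[Lemma 3.2]{Mi2} reduces every $n$ to that range.

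We normalize the Weil--Petersson form $\WP$ so that the unit speed twist along a geodesic is the Hamiltonian flow of its length. Then $\WP$ represents $\omega$ and has continuous local potentials on $\BM_g$ \cite{W1,W2,W3}. Hence $\kappa$ carries a continuous hermitian metric, smooth over $\MM_g$, with Chern form $\WP/2\pi^2$.

\section{Grafting along a geodesic}\label{sec:graft}

Let $D=\omega-\sum t_i\delta_i$ on $\BM_g$, where all $t_i/2\pi^2$ are positive and rational. Let $\sigma$ be a nonzero section of $mD/2\pi^2$. We view it as a section of $m\kappa$ and put
$$u=\frac{2\pi^2}m\log\|\sigma\|^2.$$
Then $dd^cu\ge-\WP$, where $dd^c\log|z|^2$ is the unit mass at $0$. Since $\sigma$ vanishes on the boundary, $u$ attains its maximum at a point $X\in\MM_g$.

\begin{lemma}\label{lem:graft}
We have $\ell_i(X)^2\ge2t_i$ for every $i$.
\end{lemma}

\begin{proof}
Let $\gamma$ realize $\ell=\ell_i(X)$. For $\zeta=x+\mathrm iy$ with $y\ge0$, twist $X$ by $x$ along $\gamma$ and insert a flat cylinder of height $y$. This gives a projective surface $P(\zeta)$ that depends holomorphically on $\zeta$, up to and across the real axis \cite{Mc1}. Let $f(\zeta)$ be the underlying point of Teichm\"uller space, and write $f^*\WP=w\,dx\wedge dy$.

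The cylinder and a fixed collar around it have a coordinate $z\in\mathbb C/\ell\mathbb Z$, and $e^z$ is a projective chart for $P(\zeta)$. Let $\Phi_\zeta(z)$ be the developing map of the Fuchsian structure of $f(\zeta)$. With $S$ the Schwarzian derivative, set
$$p(\zeta)=\int_0^\ell\Big(S\Phi_\zeta+\frac12\Big)dz.$$
The integrand is the quadratic differential by which the two projective structures differ. Up to a constant factor, $p$ is its pairing with $f'(\zeta)$. The Fuchsian section minus a holomorphic section of the bundle of projective structures is a $(1,0)$-form, whose $\bar\partial$ is a constant multiple of $\WP$, see \cite{ZT} or \cite[Theorem 7.1]{Mc2}. Therefore $p_x+\mathrm ip_y=c_0w$ for a constant $c_0$.

We compute $c_0$ on the real axis. Let $\ell(\zeta)$ be the length of $\gamma$ on $f(\zeta)$. Normalize $\Phi_\zeta=e^h$ so that $h(z+\ell)=h(z)+\ell(\zeta)$. Uniformization depends smoothly on parameters, so $h'=1+O(y)$ on a fixed strip. Since $S\Phi_\zeta=Sh-\frac12h'^2$, we get
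$$p(\zeta)=\ell-\ell(\zeta)+O(y^2).$$
On $y=0$ the vector $\partial_x$ is the twist field, and grafting shortens $\gamma$. Hence $0<w=-\partial_y\ell(\zeta)=p_y$ there, and $c_0=\mathrm i$.

It follows that there is a real function $\varphi$, periodic in $x$, with
$$\varphi_y=\operatorname{Re}p,\quad\varphi_x=\operatorname{Im}p,\quad\Delta\varphi=w,\qquad \varphi=0\text{ and }d\varphi=0\text{ on }y=0.$$
The map $\Phi_\zeta$ is univalent on a strip of height $y$. By the Kraus--Nehari inequality, $|S\Phi_\zeta|\le24/y^2$ on the middle line. Thus $p\to\ell/2$, and $\varphi=\ell y/2+o(y)$ as $y\to\infty$.

The family descends to the punctured disc with coordinate $q=e^{2\pi\mathrm i\zeta/\ell}$. Its monodromy is the Dehn twist about $\gamma$, so it extends to a stable family in which $\gamma$ is pinched at $q=0$. Hence $u\circ f\le t_i\log|q|^2+O(1)$. The subharmonic function $U=u\circ f+4\pi\varphi$ therefore satisfies
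$$U\le-4\pi\Big(\frac{t_i}\ell-\frac\ell2\Big)y+o(y).$$
Suppose that $\ell^2<2t_i$. Then $U+c_1y\to-\infty$ for some $c_1>0$, and the maximum principle gives $U+c_1y\le\max u=U(0)$. This is impossible, because $dU(0)=0$.
\end{proof}

\begin{proposition}\label{prop:cover}
Suppose that $\mathcal N$ Teichm\"uller balls of radius $\rho$ cover the set of $X\in\MM_g$ with $\ell_i(X)^2\ge2t_i$ for all $i$. Then $v(D)\le C_\rho^g\,\mathcal N$, where $C_\rho$ depends only on $\rho$.
\end{proposition}

\begin{proof}
Lift the centres to Teichm\"uller space, and suppose that $\sigma\ne0$ vanishes to order $M$ at each of them. By Lemma~\ref{lem:graft}, some Teichm\"uller disc $f$ sends $0$ to a centre and a point $z_0$ to the maximum point $X$, with $|z_0|\le r_1=\tanh\rho$. Fix $r_2\in(r_1,1)$.

By Cauchy--Schwarz, the Weil--Petersson norm is $O(\sqrt g)$ times the Teichm\"uller norm. So for some $C=C(\rho)$ the function
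$$u\circ f+Cg|z|^2-\frac{2\pi^2M}m\log|z/r_2|^2$$
is subharmonic on $|z|\le r_2$. Comparing its value at $z_0$ with its boundary values gives $M<C'gm$. A section is thus determined by its jets of order $\lceil C'gm\rceil$ at the centres. With $N=3g-3$ we obtain $v(D)\le\mathcal N(2\pi^2C'g)^N/N!$.
\end{proof}

\section{Restricting to the boundary}\label{sec:restrict}

Fix $0<\varepsilon<1/20$, and let $\eta$ be small in terms of $\varepsilon$. In this section the index $j$ satisfies $0\le j\le g/2$. Put
$$l_j=(1-\varepsilon)L_j\quad(j\le\eta g),\qquad l_j=j\quad(j>\eta g),\qquad t_j=l_j^2/2.$$
Thus $l_j\ge j$. Let $J=\lceil2/\varepsilon\rceil$, $K=\lceil g^{1-\varepsilon/2}\rceil$ and $g'=g+JK$.

\begin{lemma}\label{lem:stratum}
For large $g$, there are $h\in[g,g']$, $n\le2K$ and weights $0\le s_q=O(\log^2g)$ such that $\omega+\sum s_q\psi_q-\sum t_j\delta_j$ is big on $\BM_{h,n}$.
\end{lemma}

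\begin{proof}
Write $E=\sum_{j\le J}t_j\delta_j$ and $E'=\sum_{j>J}t_j\delta_j$. By \eqref{eq:glue} and \eqref{eq:filter}, on $\BM_{g'}$ we have
$$V_{g'}-v(\omega-E')\le\sum_{j>J}t_j\,V_{j,1}(l_j)\,V_{g'-j,1}(l_j).$$
Put $Q=g/j$. By \eqref{eq:vol},
$$V_{j,1}V_{g'-j,1}\le C\binom{2g'-2}{2j-1}^{-1}V_{g'}\le C\,Q^{1-2j}\,V_{g'}.$$
For $j>\eta g$, the $j$th term of the sum is therefore at most $Cj^2(e/4)^jV_{g'}$. For $j\le\eta g$ we also use $V_{j,1}(l_j)\le(l_j/j)^{6j}V_{j,1}(j)$. The term is then at most
$$Cj^2(4\log Q)^{6j+2}e^{j/2}Q^{1-2\varepsilon j}\,V_{g'}\le C\,Q^{-\varepsilon j}\,V_{g'},$$
because $\varepsilon j>2$ and $Q\ge1/\eta$. The sum is thus $o(V_{g'})$, and $v(\omega-E')\ge V_{g'}/2$.

Now take $j_1,\dots,j_k\in[0,J]$ and $0\le\tau_1\le\dots\le\tau_k\le1$ with $k\le K$. Pass successively to the first factors of the domains of $\xi_{j_1},\dots,\xi_{j_k}$. We arrive at a space $\BM_{h,n}$ with $h\ge g$. Give each marked point created at step $e$ the weight $s_q=\tau_et_{j_e}$, and let
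$$D_k(\tau)=\omega+\sum s_q\psi_q-E'-\tau E.$$
Suppose that none of the classes $D_k(1)$ is big. Then \eqref{eq:glue} and \eqref{eq:filter} give
$$v(D_k(\tau_k))\le\sum_{j_{k+1}\le J}t_{j_{k+1}}u_{j_{k+1}}\int_{\tau_k}^1v(D_{k+1}(\tau_{k+1}))\,d\tau_{k+1},$$
where $\tau_0=0$, $u_0=1$ and $u_j=2V_{j,1}(l_j)$ for $j\ge1$. The factor $2$ allows for the elliptic involution.

Iterate $K$ times, drop the boundary terms from $D_K$, and apply \eqref{eq:vol}. A step of type $j\ge1$ lowers $2h-2+n$ by $2j-1$, and a step of type $0$ preserves it. The $\tau_e$ range over a simplex of volume $1/K!$. Hence
$$v(\omega-E')\le CV_{g'}\frac{\Lambda^K}{K!},\qquad\Lambda=t_0e^{l_0}+\sum_{j=1}^Jt_ju_je^{l_j/2}g^{1-2j}\le g^{1-\varepsilon+o(1)}.$$
Since $\Lambda=o(K)$, this contradicts $v(\omega-E')\ge V_{g'}/2$.
\end{proof}

We have imposed vanishing only along unmarked tails. When points are forgotten, tails carrying a marked point contribute as well. The next proof shows that vanishing along them is automatic.

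\begin{lemma}\label{lem:forget}
Let $h\ge g$ and $a,s_q\ge0$. Suppose that $D=a\kappa+\sum_{q\le n+1}s_q\psi_q-\sum b_j\delta_j$ is pseudoeffective on $\BM_{h,n+1}$. Put $e=(a+s_{n+1})/(2h-2+n)$. Then
$$(a+e)\kappa+\sum_{q\le n}s_q\psi_q-\sum_j(b_j-4j^2e)\delta_j$$
is pseudoeffective on $\BM_{h,n}$.
\end{lemma}

\begin{proof}
After adding a small multiple of $\kappa$, we may assume that $D$ is effective. Put $a'=a+s_{n+1}$. For $j\ge1$, let $\delta_j'$ be the divisor where a tail of genus $j$ carries the last marked point and no other. If $n=0$ and $h=2j$, then $\delta'_j=\delta_j$ is already a pullback from $\BM_h$, and we omit this $j$ from the sums involving $\delta_j'$.

Moving the last point along a fixed tail gives a covering curve $T$ of $\delta'_j$, with
$$T\cdot\delta_j'=-1,\qquad T\cdot\delta_j=1,\qquad T\cdot\kappa=T\cdot\psi_{n+1}=2j-1.$$
The other classes in $D$ have degree zero on $T$. So $D$ contains $\delta_j'$ with multiplicity at least $-T\cdot D=b_j-(2j-1)a'$.

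Subtract these multiples, and let $\pi$ forget the last point. Up to divisors on which $\psi_{n+1}$ is trivial, the resulting effective class is
$$\pi^*\Big(a\kappa+\sum_{q\le n}s_q\psi_q-\sum b_j\delta_j\Big)+a'\Big(\psi_{n+1}+\sum_{j\ge1}(2j-1)\delta_j'\Big).$$
Multiply by the nef class $\psi_{n+1}$ and push forward. The lemma follows from $\pi_*\psi_{n+1}=2h-2+n$, $\pi_*\psi_{n+1}^2=\kappa$ and $\pi_*(\psi_{n+1}\delta_j')=(2j-1)\delta_j$.
\end{proof}

\begin{theorem}\label{thm:exist}
For large $g$, the class $\omega-(1-\varepsilon)\sum t_j\delta_j$ is big on $\BM_g$.
\end{theorem}

\begin{proof}
Start from Lemma~\ref{lem:stratum} and forget all marked points by Lemma~\ref{lem:forget}. It remains to lower the genus to $g$.

Suppose that $a\kappa-\sum b_j\delta_j$ is pseudoeffective on $\BM_h$, with $h>g$, $a\le4\pi^2$ and $b_j>0$. After an arbitrarily small perturbation it is the class of an effective rational divisor, and the coefficient of every boundary class is negative. Remove the component $\delta_0$ from this divisor. This replaces $b_0$ by some $b_0'\ge b_0$. Every $X\in\MM_h$ has $\ell_0(X)=O(\log h)$ \cite{BS}, so Lemma~\ref{lem:graft} gives $b_0'=O(\log^2g)$. Pulling back by $\xi_0$ shows that $a\kappa+b_0'(\psi_1+\psi_2)-\sum b_j\delta_j$ is effective on $\BM_{h-1,2}$. We forget the two points and repeat.

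In all we use Lemma~\ref{lem:forget} $O(K)$ times, with $e=O(\log^2g/g)$ each time. The numbers $e$ sum to $o(1)$. As $t_j\ge j^2/2$, we keep $a=2\pi^2+o(1)$ and $b_j\ge(1-o(1))t_j$ throughout, uniformly in $j$. Since $\kappa$ is ample, the theorem follows.
\end{proof}

We have $24\pi^2\lambda=\omega+2\pi^2\delta$ and $(1-\varepsilon)/48\pi^2>1/500$. So Theorem~\ref{thm:exist} proves Theorem~\ref{thm:main}(i), with $3\varepsilon$ in place of $\varepsilon$, for every small enough $\eta$.

\section{Triangulating a surface of large systole}\label{sec:graph}

We turn to Theorem~\ref{thm:rare}. Fix $\varepsilon$ and $c$, and put
$$I=\lceil10/\varepsilon\rceil,\qquad\alpha=\min(\varepsilon,c)/300.$$
We choose a large number $R$, then a small $\eta$, and finally let $g$ be large. Put $\theta=R^{-4}$. From now on $C$ denotes absolute constants, while $O(\cdot)$ and $o(\cdot)$ may depend on $\varepsilon$, $c$ and $R$. Let $X\in\MM_g$ have systole at least $c\log g$.

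We will use an elementary fact, proved by splitting off one hyperbolic plane at a time.
\begin{itemize}
\item[$(*)$] If an alternating form has rank at least $2i$, then every spanning set contains $2i$ vectors with nonsingular Gram matrix.
\end{itemize}

\begin{lemma}\label{lem:top}
Let $1\le i\le g/2$, and let $\Gamma\subset X$ be a connected finite union of geodesic arcs. If the intersection form on $H_1(\Gamma,\bbF_2)$ has rank at least $2i$, then $\ell_i(X)\le2\operatorname{length}(\Gamma)$.
\end{lemma}

\begin{proof}
Apply $(*)$ to the fundamental cycles of a spanning tree of $\Gamma$. The tree and the $2i$ chosen edges have a regular neighbourhood of genus $i$ with one boundary curve. This curve runs twice along each edge.
\end{proof}

Take a maximal $R$-separated set in $X$. It has $n\le Ce^{-R/2}g$ points. Its Delaunay triangulation has $F=4g-4+2n$ triangles, each with sides at least $R$ and circumradius at most $R$. Let $G\subset X$ be the dual trivalent ribbon graph. We identify its vertices with triangles, and its half-edges with sides of triangles. The triangles range over a compact family, so surfaces with isomorphic $G$ lie within Teichm\"uller distance $\rho=\rho(R)$ of each other.

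A generic geodesic segment in $X$ records a reduced path in $G$, that is, a path without backtracking. We call this path a \emph{piece} if the segment has length at most $R^2$. Single edges are pieces, and so are subpaths and reverses of pieces. The \emph{cost} of a path is the least number of pieces into which it can be cut.

\begin{lemma}\label{lem:pieces}
There are numbers $B=e^{R^2+CR}$, $B_0=e^{R^2-CR}$ and $k\le e^{CR}$ with the following properties.
\begin{enumerate}
\item[(i)] At most $B$ pieces start at each vertex. Each has at most $k$ edges and is homotopic, with fixed ends, to an arc of length at most $\log B$.
\item[(ii)] Let $Z$ be a set of at most $10\theta F$ vertices. Call a half-edge $Z$-\emph{good} if, for every $r\ge1$, at least $B_0^r$ reduced paths of cost at most $r$ begin with it and have no vertex in $Z$. Then all but $CF/R$ half-edges are $Z$-good.
\end{enumerate}
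\end{lemma}

\begin{proof}
(i) Work in the universal cover. Triangles have diameter at most $2R$, which gives the length bound. A disc of radius $x$ meets at most $Ce^{x+2R}$ triangles. This bounds $k$, and leaves $e^{R^2+CR}$ choices for the last triangle of a piece. Segments with the same first and last triangles stay within $2R$ of each other. The piece is then determined by the way an oriented line divides a set of $e^{CR}$ points, and the number of ways is at most quadratic in the number of points.

(ii) Give the oriented segments of length $R^2$ the Liouville measure, with total mass the area of $X$. It is invariant under reversal. The \emph{mass} of a side of a triangle is the measure of the segments that start in the triangle and leave through this side. For an ideal triangle it would be $\pi/3$. The angles of our triangles sum to $2\pi n$. So in all but $Cn$ triangles, each side has mass in $[1.04,1.05]$.

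Discard the other triangles, the triangles of $Z$, and all segments meeting any of them. The segments meeting one triangle have measure at most $CR^3$, so we lose mass at most $CF/R$. Call a side \emph{live} if its remaining mass is at least $0.1$. As long as some triangle has at most one live side, discard it, with the segments that start or end in it.

Such a triangle has already lost mass at least $1.88$. Discarding it takes mass at most $1.25$ from the others. If this happens $N$ times, then $1.88N\le CF/R+1.25N$. Hence, at the end, all but $CF/R$ half-edges are live sides of surviving triangles.

The segments recording a given piece have measure at most $e^{-R^2+CR}$, since their last triangle subtends at most such an angle. So the surviving segments through a live side record at least $e^{R^2-CR}$ pieces. Each ends in a triangle with two live sides, and can be continued without backtracking. A path arises from at most $k^r$ sequences of $r$ pieces, and (ii) follows.
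\end{proof}

We take $R$ so large that $B_0\ge B^{1-\alpha^2}$. At most $B^r$ paths of cost at most $r$ start at a given vertex. Cutting a path in two raises the total cost by at most one. Therefore
\begin{equation}\label{eq:through}
\text{at most $(r+2)B^{r+1}$ paths of cost at most $r$ contain a given vertex.}
\end{equation}

Next we set up the counting. A \emph{labelled graph} is a pairing of the half-edges of $F$ numbered trivalent vertices, together with the list of pieces at each vertex. Pieces are written as sequences of turns, so the lists take $e^{O(F)}$ values. If $M$ edges are cut, leaving their half-edges unpaired, the number of possible results is at most
\begin{equation}\label{eq:cut}
F^{3F/2-M}e^{O(F)}.
\end{equation}
Call a family of surfaces \emph{sparse} if, for each $F$, it gives rise to at most $F^{(3/2-c_0\theta)F}e^{O(F)}$ labelled graphs, where $c_0>0$ does not depend on $R$.

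A connected ribbon graph has at least $F!/3F$ labellings. Also $F\le(4+Ce^{-R/2})g$, and $e^{-R/2}$ is much smaller than $c_0\theta$. Hence a sparse family is covered by $g^{(2-c_0\theta)g}$ balls of radius $\rho$. It suffices to show that the surfaces in Theorem~\ref{thm:rare} form a sparse family.

Put $r_0=\lfloor(1-\alpha)\log_BF\rfloor$. By a cycle we mean a simple closed path.

\begin{proposition}\label{prop:clean}
Outside a sparse family, one can delete at most $3\theta F$ edges from $G$ so that the remaining graph $G_0$ has these properties.
\begin{enumerate}
\item[(i)] No cycle is zero in $H_1(X,\bbF_2)$.
\item[(ii)] No cycle has cost at most $r_0$.
\item[(iii)] Any two vertices are joined by at most $(\log g)^{O(1)}$ reduced paths of cost at most $r_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The kernel of $H_1(G,\bbF_2)\to H_1(X,\bbF_2)$ has dimension $n-1$. So (i) takes fewer than $n\le\theta F/2$ deletions.

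For (ii), repeatedly delete the first edge of a cycle of cost at most $r_0$. Suppose this can be done $M=\lceil\theta F\rceil$ times. Cut these $M$ edges in $G$. At one half-edge of each, record the rest of its cycle as a sequence of pieces. There are $B^{r_0M}e^{O(F)}$ possible records. They determine $G$, because the record of the most recently deleted missing edge can always be followed, and it leads to the other end of that edge. By \eqref{eq:cut}, at most $F^{3F/2-\alpha M}e^{O(F)}$ labelled graphs occur. So the family is sparse.

Once (ii) holds, reduced paths of cost at most $r_0$ are simple. Put $J=\lceil4/\alpha\rceil$. Suppose two vertices are joined by such paths $\gamma_0,\dots,\gamma_J$, where each $\gamma_a$ with $a\ge1$ has an edge $e_a$ that lies on no earlier one. Delete $e_1,\dots,e_J$. Record the two vertices, and for each $a\geq 1$ the two parts of $\gamma_a$ that lead from them to $e_a$. This record takes at most $F^{2+(1-\alpha)J+o(1)}\le F^{J-1}$ values, and it allows us to restore $e_1,\dots,e_J$ in turn. If the operation can be performed $M=\lceil\theta F/J\rceil$ times, we restore $G$ by undoing the operations in reverse order. Then at most $F^{3F/2-M}e^{O(F)}$ labelled graphs occur, and again the family is sparse.

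Otherwise the process stops. All the paths in (iii) between two given vertices then lie in the union of $J$ of them, which has $O(\log g)$ vertices. By (ii), a reduced path with at most $r_0/2$ edges is determined by its ends. A path in (iii) has at most $kr_0$ edges, so it is determined by $O(1)$ of its vertices.
\end{proof}

From now on we assume that $G_0$ exists. Let $Z_0$ be the set of ends of the deleted edges, so that $|Z_0|\le6\theta F$.

\section{Cutting off a subsurface of bounded genus}\label{sec:small}

Fix $0\le i\le I$, and put
$$m=\max(2,2i+1),\qquad r=\Big\lfloor\frac12\Big(1-\frac1m+10\alpha\Big)\log_BF\Big\rfloor.$$
Since $11m\alpha<1$, we have $2r\le r_0$. We look for two small trees joined by $m$ disjoint paths.

Enter a vertex of $G$ along a half-edge and keep turning left. The first $m$ vertices visited form a \emph{comb}. The edges leaving them on the right are its \emph{teeth}, numbered in order. There are $3F$ combs, and each half-edge begins the $a$th tooth of exactly one of them.

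For a set $Z\supset Z_0$ of vertices, let $G_1\subset G_0$ be the graph obtained by removing $Z$ from $G$. Let $Y$ be the set of vertices at which at least $B_0^r$ reduced paths of $G_1$ of cost at most $r$ start.

\begin{lemma}\label{lem:combs}
One can choose $Z$ to contain $\lceil\theta F/m\rceil$ disjoint combs of $G_0$, all of whose teeth end in $Y$.
\end{lemma}

\begin{proof}
Select each comb independently with probability $\theta/m$. Let $Z$ be the union of $Z_0$ and the selected combs. With probability tending to one, $|Z|\le10\theta F$. By Lemma~\ref{lem:pieces}, the expected number of combs whose teeth are all $Z$-good is at least $F$.

For a comb $x$, define $Z^x\subset Z$ by ignoring the selection of $x$. This set is independent of whether $x$ is selected. Hence the expected number of selected combs $x$ whose teeth are all $Z^x$-good is at least $\theta F/m$.

Such a comb is disjoint from $Z_0$ and from the other selected combs. A reduced path of cost at most $r$ that leaves along a tooth and avoids $Z^x$ cannot return to $x$, by Proposition~\ref{prop:clean}(ii). After its first edge it lies in $G_1$.
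\end{proof}

A \emph{fork} is an ordered pair of reduced paths in $G_1$, each of cost at most $r$, with the same last vertex. It \emph{joins} their first vertices. Define a graph $\mathcal H$ on $Y^m$ as follows. Distinct tuples $y,y'$ are adjacent if there are $m$ pairwise disjoint forks, the $a$th of which joins $y_a$ to $y'_a$.

\begin{lemma}\label{lem:dense}
Every $A\subset Y^m$ with $|A|\ge F^{m-\alpha}$ contains a tuple with at least $F^{m-1+\alpha}$ neighbours in $A$.
\end{lemma}

\begin{proof}
At least $|A|B_0^{mr}$ tuples of paths start in $A$, and they end in at most $F^m$ tuples of vertices. By Cauchy--Schwarz, the number of $m$-tuples of forks joining two elements of $A$ is at least
$$|A|^2B_0^{2mr}F^{-m}\ge F^{m-3\alpha}B^{2mr}.$$

There are at most $FB^{2r}$ forks. By \eqref{eq:through}, each meets at most $F^{o(1)}B^{2r}$ forks. So at most $F^{m-1+o(1)}B^{2mr}$ of our tuples fail to be disjoint.

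The \emph{handle} of a fork is the longest common final part of its two paths. Counting from the vertex where it begins, at most $FB^{2r+2-h}$ forks have a handle of cost $h$. So only $O(F^{m-4\alpha}B^{2mr})$ tuples contain a handle of cost more than $4\alpha\log_BF$. At least half of our tuples remain after both kinds are removed.

A fork is determined by a reduced path of cost at most $2r$ between the vertices it joins, a vertex on this path, and the handle. By Proposition~\ref{prop:clean}(iii), each pair $(y,y')$ arises from at most $F^{4m\alpha+o(1)}$ of the remaining tuples. Since $B^{2mr}=F^{m-1+10m\alpha+o(1)}$ and $m\ge2$, at least $F^{2m-1+8\alpha}$ pairs arise. At most $F^m$ of them have $y=y'$. As $|A|\le F^m$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:small}
For $0\le i\le I$, the surfaces under consideration with $\ell_i(X)>(1+\varepsilon)L_i$ form a sparse family.
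\end{theorem}

\begin{proof}
Let $M=\lceil\theta F/m\rceil$. The ends of the teeth of the $M$ combs in Lemma~\ref{lem:combs} form a set $\mathcal I\subset Y^m$.

Suppose that two elements of $\mathcal I$ are adjacent in $\mathcal H$. Each fork contains a simple path of cost at most $2r$ between the vertices it joins. So two combs are connected by $m$ disjoint paths, attached in the same cyclic order at both ends. For $i\ge1$ the number $m$ is odd, and this ribbon graph has one boundary component and genus $i$. Lemma~\ref{lem:top} gives
$$\ell_i(X)\le4mr\log B+O(1)\le(4i+20m\alpha)\log g+O(1)\le(1+\varepsilon)L_i.$$
For $i=0$ we get a cycle in $G_0$, homotopic to a curve of length at most $(1+20\alpha)\log g+O(1)$. It is nonzero in homology, so $\ell_0(X)\le(1+\varepsilon)L_0$. For the surfaces in the theorem, $\mathcal I$ is therefore an independent set of $\mathcal H$.

We count such sets by the method of Kleitman and Winston \cite{KW}. Begin with $A=Y^m$. While $|A|\ge F^{m-\alpha}$, take the first element of largest degree in $A$. If it is not in $\mathcal I$, remove it. If it is in $\mathcal I$, record it, and remove it and its neighbours. By Lemma~\ref{lem:dense}, at most $F^{1-\alpha}$ elements are recorded, and they determine the final set $A$. Hence $\mathcal I$ lies in one of $e^{o(F)}$ sets of size at most $2F^{m-\alpha}$, which depend only on $\mathcal H$.

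Now cut the $mM$ teeth, and specify $Z$ and the combs in one of $e^{O(F)}$ ways. These data determine $\mathcal H$. To recover $G$ up to $e^{O(F)}$ choices, it is enough to give the tuple of each comb. By \eqref{eq:cut}, the number of labelled graphs is at most
$$F^{3F/2-mM}F^{(m-\alpha)M}e^{O(F)}=F^{3F/2-\alpha M}e^{O(F)}.\qedhere$$
\end{proof}

\section{Cutting off a subsurface of large genus}\label{sec:large}

Let $I<i\le\eta g$. Here no further surfaces need to be excluded. Put
$$Q=g/i,\qquad\nu=\lfloor\varepsilon i/5\rfloor,\qquad s=30\alpha\log Q,\qquad r=\lfloor(1-2\alpha)\log_BQ\rfloor.$$
The number $Q\ge1/\eta$ is as large as we wish, and implied constants do not depend on it. Note that $\nu\ge\varepsilon i/10$, and that the systole exceeds $4s$. Moreover,
\begin{equation}\label{eq:mult}
\text{at most $Q^\alpha$ reduced paths of cost at most $r$ join two vertices of $G_0$.}
\end{equation}
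For $Q>g^{c/3}$ this follows from Proposition~\ref{prop:clean}(iii). For smaller $Q$, two such paths would give a cycle homotopic to a curve shorter than the systole, contrary to Proposition~\ref{prop:clean}(i).

Call a triangle \emph{good} if it has a $Z_0$-good side. The other triangles have total area at most $Cg/R$.

\begin{lemma}\label{lem:centres}
Either $\ell_i(X)\le L_i$, or there are $\nu$ points of $X$, called centres, with the following properties.
\begin{enumerate}
\item[(i)] They lie on a connected union $\Gamma_0$ of geodesic arcs of total length $O(i)$.
\item[(ii)] For at least half of the centres $x$, at least $4/5$ of the disc of radius $s$ about $x$ consists of points that lie in good triangles and are closer to $x$ than to any other centre.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fubini's theorem, outside a set of area $Cg/R$, good triangles fill $9/10$ of the disc of radius $s$ about a point. At least half of the triangles contain such a point. Let $d$ be large in terms of $\varepsilon$, and let $T$ be large in terms of $d$ and $R$. Cut a spanning tree of $G$ into connected parts with between $Ti$ and $4Ti$ vertices. In some part, half of the triangles contain such a point. From these points choose $\nu$ centres at mutual distance at least $d$. Then (i) holds.

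Whenever the Voronoi cells of two centres share a boundary arc within distance $s$ of them, join the centres by two radii to a point of that arc. This gives an embedded simple graph with edges of length at most $2s$.

If it has more than $3\nu+6i$ edges, then by Euler's formula its regular neighbourhood has genus more than $i$. Close up each edge by fixed paths in $\Gamma_0$ to a base point, and choose $2i$ of these loops by $(*)$. Lemma~\ref{lem:top} gives $\ell_i(X)\le8is+O(i)\le L_i$.

Otherwise half of the centres have degree at most $C/\varepsilon$. Each neighbour removes from the disc a half-plane at distance at least $d/2$, which subtends an angle at most $Ce^{-d/2}$. For large $d$ this gives (ii).
\end{proof}

Assume that we are in the second case. Divide each disc in (ii) into $\lceil Q^{13\alpha}\rceil$ equal sectors. In at least half of them, the points described in (ii) fill half of the area. Call these sectors \emph{active}. In each, fix a set of such points with exactly half of its area. There are $\asymp\nu Q^{13\alpha}$ active sectors, each of area $\asymp Q^{17\alpha}$.

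At each good triangle fix $p=\lceil B_0^r\rceil\ge Q^{1-3\alpha}$ reduced paths in $G_0$ of cost at most $r$. An \emph{arm} consists of a point $y$ in one of the fixed sets and one of the $p$ paths at the triangle of $y$. Its \emph{stem} is the radius from the centre to $y$. Its \emph{tail} goes from $y$ to the vertex of $G$ in the same triangle and then follows the path. We measure sets of arms by area in $y$, giving each path weight $1/p$. The total mass is $\asymp\nu Q^{30\alpha}$.

\begin{lemma}\label{lem:arms}
There are at least $4i+6\nu$ active sectors, each with one chosen red arm and one chosen blue arm, such that the following hold. The arms of each colour end in a set of at most $\nu$ vertices. A red arm and a blue arm can meet only at their initial points.
\end{lemma}

\begin{proof}
We use three estimates.
\begin{enumerate}
\item[(a)] An arm meets $O(\log Q)\le Q^\alpha$ triangles.
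\item[(b)] By \eqref{eq:through}, the arms whose tails visit a given triangle have mass at most $\pi(r+2)B^{r+1}/p\le Q^\alpha$.
\item[(c)] Suppose that in each of $N$ active sectors, arms of at least half the mass are allowed. Then there is a set of at most $\nu$ vertices in which allowed arms from at least $NQ^{-6\alpha}$ of these sectors end.
\end{enumerate}
To prove (c), note that by \eqref{eq:mult} the allowed arms of a sector have at least $p/2Q^\alpha\ge Q^{1-5\alpha}$ different ends. Since $\nu/F\asymp1/Q$, a sample of $\nu$ random vertices contains one of them with probability at least $Q^{-6\alpha}$.

Call a triangle \emph{busy} if it contains a centre, or if the arms whose stems meet it have mass more than $Q^{3\alpha}$. By (a) there are $O(\nu Q^{28\alpha})$ busy triangles. By (b), the arms whose tails visit one have mass $O(\nu Q^{29\alpha})$, a negligible part of the total. Allow all other arms. By (c), we can choose one red arm in each of $\gg\nu Q^{7\alpha}$ sectors. These sectors carry arms of total mass $\gg\nu Q^{24\alpha}$.

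The red arms meet $O(\nu Q^{14\alpha})$ triangles. The arms whose tails visit one of these have mass $O(\nu Q^{15\alpha})$. Red tails avoid busy triangles, so the arms whose stems meet a triangle of a red tail have mass $O(\nu Q^{17\alpha})$. Stems stay in their own Voronoi cells, so those that meet a red stem away from its centre have mass zero. Allow all other arms in the sectors that have a red arm. By (c), we can choose blue arms in $\gg\nu Q^\alpha$ of these sectors. This exceeds $4i+6\nu$ when $Q$ is large.
\end{proof}

\begin{theorem}\label{thm:large}
If $G_0$ exists, then $\ell_i(X)\le(1+\varepsilon)L_i$ for all $I<i\le\eta g$.
\end{theorem}

\begin{proof}
Regard the arms of Lemma~\ref{lem:arms} as the edges of an abstract graph $\mathcal A$ mapping to $X$. Its vertices are the centres, the red ends and the blue ends, at most $3\nu$ in all. We bound the rank of the intersection form on $H_1(\mathcal A,\bbF_2)$ from below.

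Suppose that $t_x$ of the chosen sectors are at the centre $x$. Going around $x$, the colour of the stems changes at least $t_x$ times. So at least $t_x/2$ red stems alternate with equally many blue stems. An even set of red stems and an even set of blue stems have a local intersection number at $x$, modulo two. The alternating stems show that this pairing has rank at least $t_x/2-1$.

The sum of the local pairings has rank at least $(4i+6\nu)/2-\nu$. To obtain classes in $H_1(\mathcal A,\bbF_2)$, we also require an even number of arms at each end. This is at most $\nu$ linear conditions for each colour. The colours meet only at the centres, so the sum of the local pairings is the intersection number of a red class with a blue class. Hence the intersection form has rank at least $2i$.

Apply $(*)$ to the fundamental cycles of a spanning forest of $\mathcal A$. We obtain at most $2i+3\nu$ arms that still carry a form of rank $2i$. Replace each by the homotopic geodesic arc, of length at most $s+2R+r\log B$, and add $\Gamma_0$ to make the union connected. By Lemma~\ref{lem:top},
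$$\ell_i(X)\le2(2i+3\nu)(1+28\alpha)\log Q+O(i)\le(1+\varepsilon)\,4i\log Q.\qedhere$$
\end{proof}

Proposition~\ref{prop:clean} and Theorems~\ref{thm:small} and~\ref{thm:large} show that the surfaces in Theorem~\ref{thm:rare} form a sparse family. This proves that theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $0<\varepsilon<1/10$. We prove the statement with $10\varepsilon$ in place of $\varepsilon$. It is enough to treat a nonzero effective divisor with no boundary component, so that $a>0$ and all $b_j\ge0$. Suppose that $b_i>(1+10\varepsilon)\beta_ia$. Then
$$D_1=\omega+2\pi^2\delta-(1+10\varepsilon)\frac{L_i^2}2\delta_i$$
is effective. By Theorem~\ref{thm:exist}, so is $D_2=\omega-c_1(\log g)^2\delta$ for an absolute constant $c_1\in(0,1)$. Put
$$D=(1-2\varepsilon)D_1+\varepsilon D_2+\varepsilon\omega=\omega-\sum t_j\delta_j.$$
For large $g$ we have $2t_j>\varepsilon c_1\log^2g$ for all $j$, and $2t_i>(1+\varepsilon)^2L_i^2$. Lower the $t_j$ slightly to make the $t_j/2\pi^2$ rational. Since $D-\varepsilon\omega$ is effective, \eqref{eq:vol} gives
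$$v(D)\ge\varepsilon^{3g-3}V_g\ge g^{2g}e^{-O(g)}.$$
Now take $\eta$ and $c'$ from Theorem~\ref{thm:rare} with $c=\sqrt{\varepsilon c_1}$. If $i\le\eta g$, then Proposition~\ref{prop:cover} gives $v(D)\le g^{(2-c')g}e^{O(g)}$. This is a contradiction for large $g$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:exist} and Lemma~\ref{lem:graft}, in every large genus there is a hyperbolic surface whose separating simple closed geodesics all have length at least $(4-o(1))\log g$. On a Weil--Petersson random surface the shortest one has length about $2\log g$ \cite{NWX}. The boundary of the effective cone is thus governed by atypical surfaces.
\end{remark}

\end{document}
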